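\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\plgcat}{plgcat}

\title{Undecidability of PL collapsibility in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simplicial complex is PL collapsible if it has a collapsible subdivision.
This property can be tested in polynomial time in dimension~2, and it is
undecidable in dimension at least~5 by a theorem of Novikov. We settle the two
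remaining dimensions: PL collapsibility is undecidable in every dimension
$d\geq 3$, even for complexes known to be contractible. The same holds for the
existence of a CAT(0) metric or of an injective metric. We also show that for
$d\geq 3$ and $1\leq k\leq d$ it is undecidable whether a connected
$d$-polyhedron is a union of $k$ PL collapsible subpolyhedra. The reduction
resembles a construction of Skotnica and Tancer, who attach a torus along a curve in
order to force this curve to be nullhomologous. We attach a twisted torus,
which forces the curve to be nullhomotopic in the link of a vertex.
\end{abstract}

\section{Introduction}
\label{s:intro}

Collapsibility, introduced by Whitehead~\cite{Whd39}, is the basic combinatorial
certificate of contractibility. A compact polyhedron is \emph{PL collapsible} if
it has a triangulation that can be reduced to a point by elementary collapses.
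(The definitions are recalled in Section~\ref{s:prelim}.) This notion lies at
the core of PL topology. For example, a PL manifold is a ball if and only if it
is PL collapsible. Zeeman's conjecture~\cite{Zee63} asserts that the
$3$-polyhedron $P\times[0,1]$ is PL collapsible for every contractible
$2$-polyhedron $P$; Dynnikov~\cite{Dyn26} has recently completed the proof that
it is equivalent to the stable Andrews--Curtis conjecture.

Is there an algorithm that recognizes PL collapsible $d$-polyhedra? For
$d\leq 2$ the choice of the triangulation is irrelevant and a greedy algorithm
works in polynomial time~\cite[Proposition~1]{ST22}. For $d\geq 5$ there is no
algorithm, since it would recognize the $d$-ball, and hence the $d$-sphere,
contrary to Novikov's theorem~\cite{VKF74,FHK26}. As far as we know, the cases
$d=3$ and $d=4$ have remained open. The hardness results available in these
dimensions go back to Tancer~\cite{Tan16}, who proved that collapsibility of a
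\emph{given} triangulation of a $3$-polyhedron is NP-complete; see
also~\cite{PT22}. We show that allowing subdivisions takes the problem from NP
all the way to undecidability.

\begin{theorem}
\label{t:main}
Let $d\geq 3$. There is no algorithm deciding whether a given $d$-dimensional
simplicial complex is PL collapsible, even if the input is restricted to
contractible complexes.
\end{theorem}

The polyhedra in the proof are very similar to each other. Each of them arises
from one fixed polyhedron by attaching a single $2$-dimensional disk along a
simple closed curve. Theorem~\ref{t:main} also has a purely combinatorial
consequence. (Adiprasito and Benedetti~\cite{AB17} use Novikov's theorem in a
similar way in higher dimensions.)

\begin{corollary}
\label{c:bound}
There is no computable function $f$ such that every PL collapsible $3$-complex
with $n$ simplices has a collapsible subdivision with at most $f(n)$ simplices.
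\end{corollary}

Collapsibility is closely tied to nonpositive curvature. White~\cite{Wht70}
proved that a $2$-complex admits a strongly convex metric if and only if it is
collapsible, and the same characterization is known for CAT(0) metrics and for
injective metrics; see~\cite{AF15,Isb64,Gor21}. Thus the existence of such
metrics on a $2$-complex can be tested in polynomial time. Our obstruction to
PL collapsibility is topological, and so it also shows that there is no
effective characterization in any higher dimension.

\begin{theorem}
\label{t:metric}
Let $d\geq 3$. Each of the following properties of a contractible
$d$-dimensional simplicial complex $K$ is undecidable.
\begin{enumerate}[(i)]
\item The polyhedron $|K|$ is PL homeomorphic to a CAT(0) cube complex.
\item The polyhedron $|K|$ admits a CAT(0) metric.
\item The polyhedron $|K|$ admits an injective metric.
\end{enumerate}
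\end{theorem}

The metrics in (ii) and (iii) have to induce the usual topology, but they need
not be polyhedral.

Finally, we consider Borghini's \emph{PL geometric category} $\plgcat(P)$, the
least number of PL collapsible subpolyhedra whose union is $P$. Borghini proved
that $\plgcat(P)\leq d+1$ for every connected $d$-polyhedron;
see~\cite[Section~1]{ST22}. Skotnica and Tancer~\cite{ST22} showed that testing
$\plgcat(P)\leq 2$ is NP-hard for $d=2$. From dimension $3$ on, every threshold
below Borghini's bound turns out to be undecidable.

\begin{theorem}
\label{t:category}
Let $d\geq 3$ and $1\leq k\leq d$. There is no algorithm deciding whether a given
connected triangulated $d$-polyhedron $P$ satisfies $\plgcat(P)\leq k$. This
holds even for inputs of one fixed homotopy type, which depends only on $k$.
\end{theorem}

The usual way to prove such results is to build a space whose fundamental group
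is trivial if and only if a given word is trivial in some group. In our setting
this meets a serious obstacle. A collapsible $3$-complex collapses to a
$2$-complex of Euler characteristic $1$. A reduction of this kind would
therefore have to deal with triviality of \emph{balanced} presentations, a
notorious problem in its own right; see~\cite{KLR26}. We avoid it by placing a
group with unsolvable word problem in the \emph{link} of a vertex, where it has
no effect on the homotopy type.

We then need a gadget that tests a loop in this link and that withstands
arbitrary subdivisions. Our gadget resembles that of~\cite{ST22}. Skotnica and
Tancer glue a torus to a complex along its longitude $\lambda$. This does no
harm in the positive instances, while every cover by two contractible
subpolyhedra has to make $\lambda$ nullhomologous without the help of the
torus~\cite[Lemma~10]{ST22}. We glue along $\lambda$ the mapping torus of a
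degree $2$ map of the circle instead. This \emph{twisted torus} keeps our
polyhedron contractible, but the polyhedron can be PL collapsible only if
$\lambda$ is nullhomotopic already in the link. For the converse, we have to
turn a nullhomotopy of $\lambda$, whose length has no computable bound, into
collapses of a polyhedron built in advance. We do so by lifting loops to
embedded `staircases' in a fixed $2$-polyhedron $S$ and by moving them with
collapses in $S\times[0,1]$.

Several other ingredients have classical origins. Obstructions to collapsibility
that compare a link with a complement were used by Cohen~\cite{Coh77} and by
Berstein, Cohen and Connelly~\cite{BCC78}. The twisted torus imposes the
Baumslag--Solitar relation $gtg^{-1}=t^2$, a standard switch in undecidability
proofs since Rabin~\cite{Rab58}. Using an interval factor to imitate homotopies
by collapses is familiar from the work on Zeeman's conjecture, for
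example~\cite{Zee63,KM83}.

\paragraph{Organization.}
Section~\ref{s:loops} contains the necessary condition that rules out the
negative instances. Theorems~\ref{t:main} and~\ref{t:metric} and
Corollary~\ref{c:bound} are proved in Section~\ref{s:reduction}, and
Theorem~\ref{t:category} is proved in Section~\ref{s:category}.

\section{Preliminaries}
\label{s:prelim}

\paragraph{Complexes and polyhedra.}
All simplicial complexes are finite and all polyhedra are compact; we refer
to~\cite{Hud69,RS82} for the background. The polyhedron of a complex $K$ is
denoted by $|K|$, although we drop the bars when there is no risk of confusion.
Arcs, disks and simple closed curves are always piecewise linear. For a vertex
$v$ of $K$, we write $\lk(v,K)$ for its link and $K-v$ for the subcomplex of all
simplices that do not contain $v$. The cone over $X$ with apex $v$ is $v*X$.
Algorithms receive abstract simplicial complexes as their input.

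\paragraph{Collapsibility and PL collapsibility.}
Suppose that a nonempty simplex $\sigma\in K$ is a proper face of exactly one
simplex $\tau\in K$. The removal of $\sigma$ and $\tau$ is an \emph{elementary
collapse}, and $K$ is \emph{collapsible} if a sequence of elementary collapses
reduces it to a vertex. This vertex can be prescribed arbitrarily: if we postpone
all collapses in which $\sigma$ is a vertex, we first reach a spanning tree of
$K$, and a tree collapses to any of its vertices.

It is convenient to collapse polyhedra without mentioning a triangulation.
Suppose that $P=Q\cup B$, where $Q$ is a subpolyhedron, $B$ is a PL $n$-ball and
$B\cap Q$ is a PL $(n-1)$-ball in $\partial B$. Then we say that $Q$ arises from
$P$ by \emph{collapsing $B$}. We write $P\searrow Q$ if $Q$ arises from $P$ by
finitely many such steps. By~\cite[Theorem~2.4]{Hud69}, the following conditions
on a complex $K$ are equivalent: $|K|\searrow$ a point; some triangulation of
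$|K|$ is collapsible; some subdivision of $K$ is collapsible. If they hold, we
call both $K$ and $|K|$ \emph{PL collapsible}. This property is invariant under
PL homeomorphisms, and it implies contractibility. Every cone is PL collapsible.
We also use the following standard rules.
\begin{enumerate}[({C}1)]
\item If $P\searrow Q$ and $P\cap R\subseteq Q$, then $P\cup R\searrow Q\cup R$.
\item If $Q$ is a (possibly empty) subpolyhedron of $P$, $J$ is a closed interval
and $s\in J$, then $P\times J\searrow(P\times\{s\})\cup(Q\times J)$.
\item If $P\searrow Q$, then $R\times P\searrow R\times Q$ for every polyhedron
$R$.
\end{enumerate}

\paragraph{Metrics.}
We refer to~\cite{BH99} for CAT(0) spaces. We only need that any two points of
such a space are joined by a unique geodesic, which depends continuously on its
endpoints~\cite[Proposition~II.1.4]{BH99}. A metric space is \emph{injective} if
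every metric space containing it isometrically admits a $1$-Lipschitz retraction
onto it.

\begin{theorem}[{\cite[Theorem~2]{AF15} and~\cite{MT83}; see also~\cite{vdV98,Gor21}}]
\label{t:known}
Every PL collapsible polyhedron is PL homeomorphic to a CAT(0) cube complex, and
it admits an injective metric.
\end{theorem}

\paragraph{Walks and the word problem.}
Let $o$ be a vertex of a complex $X$. A \emph{closed walk} is a sequence of
vertices $(x_0,\dots,x_m)$, $m\geq 0$, such that $x_0=x_m=o$ and each
$x_{i-1}x_i$ is an edge. By the edge-path description of $\pi_1(X,o)$, two closed
walks are homotopic (with the base point fixed) if and only if they are related
by a sequence of the following replacements of consecutive terms and their
inverses:
\begin{enumerate}[({W}1)]
\item replace $x,y,x$ with $x$;
\item replace $x,z$ with $x,y,z$, where $xyz$ is a triangle of $X$.
\end{enumerate}
Novikov and Boone proved that there is a finitely presented group with
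unsolvable word problem; see~\cite[Chapter~IV]{LS77}. After triangulating its
presentation complex, their theorem reads as follows.

\begin{theorem}[Novikov, Boone]
\label{t:word}
There is a connected $2$-dimensional simplicial complex $X$ with a vertex $o$
such that no algorithm decides whether a given closed walk is nullhomotopic
in $X$.
\end{theorem}

\section{Loops avoiding a point}
\label{s:loops}

A collapsible complex may have complicated vertex links. However, the link of a
vertex determines the homotopy type of its complement. This is essentially well
known, and we include a proof for completeness.

\begin{lemma}
\label{l:link}
Let $v$ be a vertex of a collapsible complex $K$. Then the inclusion of
$\lk(v,K)$ into $K-v$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
We use induction on the length of a sequence of elementary collapses from $K$ to
$v$. If $K$ consists only of $v$, then both complexes are empty. Otherwise, let
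the first collapse remove $\sigma\subsetneq\tau$ and let $K'$ be the result. Note
that $\sigma\neq v$. Put $A:=K-v$, $L:=\lk(v,K)$, $A':=K'-v$ and
$L':=\lk(v,K')$. By induction, $L'\hookrightarrow A'$ is a homotopy equivalence.
There are three cases.

If $v\notin\tau$, then $L=L'$ and $A$ collapses to $A'$. If $v\in\sigma$, then
$A=A'$ and $L$ collapses to $L'$, by removing the faces of $\sigma$ and $\tau$
opposite to $v$. In both cases the conclusion follows.

In the remaining case, $\tau=v*\sigma$. Then $A'=A\setminus\{\sigma\}$ and
$L'=L\setminus\{\sigma\}$, so $A=A'\cup L$ and $A'\cap L=L'$. Since
$L'\hookrightarrow A'$ is a homotopy equivalence, $A'$ strongly deformation
retracts to $L'$. Extending by the identity on $L$, we get a deformation
retraction of $A$ to $L$.
\end{proof}

We will use only the following consequence, together with its metric
counterpart.

\begin{lemma}
\label{l:loops}
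Let $P$ be a polyhedron, let $U$ be a neighborhood of a point $v\in P$ and let
$\gamma$ be a loop in $P\setminus\{v\}$. Assume that
\begin{enumerate}[(i)]
\item $\gamma$ lies in a PL collapsible subpolyhedron $Q$ of $P$; or
\item $P$ admits a CAT(0) metric or an injective metric.
\end{enumerate}
Then $\gamma$ is freely homotopic in $P\setminus\{v\}$ to a constant loop or to a
loop in $U\setminus\{v\}$.
\end{lemma}

\begin{proof}
Assume (i). If $v\notin Q$, then $\gamma$ is nullhomotopic in
$Q\subseteq P\setminus\{v\}$. If $v\in Q$, we triangulate $Q$ so that $v$ is a
vertex whose closed star lies in $U$, and we pass to a collapsible subdivision
$K$. The space $Q\setminus\{v\}$ deformation retracts radially to $|K-v|$. Thus,
by Lemma~\ref{l:link}, $\gamma$ is freely homotopic in $Q\setminus\{v\}$ to a
loop in $|\lk(v,K)|\subseteq U\setminus\{v\}$.

Assume (ii) and let $\delta$ be the metric. There is a continuous map
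$H\colon P\times[0,1]\to P$ with
\[
H(x,1)=v\qquad\text{and}\qquad \delta(x,H(x,t))\leq t\,\delta(x,v).
\]
In the CAT(0) case, $H(x,\cdot)$ is the constant speed geodesic from $x$ to $v$.
In the injective case, we embed $P$ isometrically in a Banach space, take a
$1$-Lipschitz retraction $\rho$ onto $P$, and put $H(x,t):=\rho((1-t)x+tv)$. The
inequality shows that $H(x,0)=x$, and that $H(x,t)\neq v$ whenever $x\neq v$ and
$t<1$. By compactness, $H(P\times\{t_0\})\subseteq U$ for some $t_0<1$. We get
the required homotopy by applying $H$ to $\gamma$ up to time $t_0$.
\end{proof}

\section{Undecidability of PL collapsibility}
\label{s:reduction}

Throughout this section, $X$ and $o$ are as in Theorem~\ref{t:word}. We add two
new vertices $a,b$ and the edges $oa$, $ab$, $bo$. The symbol $\mu$ stands both
for the resulting circle and for the closed walk $(o,a,b,o)$.

\subsection{Attaching twisted tori}

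Let $\lambda$ be a closed walk in $X$. Attaching a $2$-cell to $X\cup\mu$ along
$\lambda\mu^{-1}\lambda^{-1}\mu$ is the same as gluing to $X$ a torus with
longitude $\lambda$ and meridian $\mu$. We use one more copy of $\mu$.

\begin{definition}[Twisted torus]
For a closed walk $\lambda$ in $X$, let
\[
u_\lambda:=\lambda\,\mu^{-1}\lambda^{-1}\mu\,\mu .
\]
Let $Y_\lambda$ be the space obtained from $X\cup\mu$ by attaching a $2$-cell
along the closed walk $u_\lambda$.
\end{definition}

If $\lambda$ is nullhomotopic in $X$, then $u_\lambda$ is homotopic to $\mu$ in
$X\cup\mu$, and the new cell just fills the meridian. Otherwise the meridian
cannot even be moved into $X$.

\begin{lemma}
\label{l:twisted}
If $\lambda$ is not nullhomotopic in $X$, then $\mu$ is not freely homotopic in
$Y_\lambda$ to a loop in $X$.
\end{lemma}

\begin{proof}
Let $G:=\pi_1(X,o)$ and let $g\in G$ be the class of $\lambda$. By van Kampen's
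theorem,
\[
\pi_1(Y_\lambda,o)=\langle G,t\mid gtg^{-1}=t^2\rangle,
\]
where $t$ is the class of $\mu$.

We first check that $t$ is nontrivial. If $g$ has infinite order, let $A$ be the
additive group $\Z[1/2]$. If $g$ has finite order $n$, then $n\geq 2$ and we let
$A:=\Z/(2^n-1)\Z$. In both cases the cyclic group $\langle g\rangle\leq G$ acts on
$A$, with $g$ acting as multiplication by $2$. Consider the amalgamated product
\[
G':=G*_{\langle g\rangle}\bigl(A\rtimes\langle g\rangle\bigr).
\]
Both factors embed into $G'$; see~\cite[Section~IV.2]{LS77}. The inclusion of $G$
extends to a homomorphism $\pi_1(Y_\lambda,o)\to G'$ that sends $t$ to the
nonzero element $1\in A$. Hence $t$ is nontrivial.

There is also a homomorphism $\pi_1(Y_\lambda,o)\to G$ which is the identity on
$G$ and which kills $t$. If $\mu$ were freely homotopic to a loop in $X$, then
$t$ would be conjugate to some $h\in G$. Applying this homomorphism, we would get
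that $h$ is trivial. Then $t$ would be trivial as well, a contradiction.
\end{proof}

\subsection{Construction}

We want to cone off $X$ inside $Y_\lambda$. Before that, we insert a layer between
$X\cup\mu$ and the $2$-cell in which the attaching curve can be moved by
collapses.

Let $Z$ be the complex obtained from $X\cup\mu$ by adding a new vertex $p$ and
the edge $op$. Let $\Gamma$ be the $1$-skeleton of $Z$, let $J:=[-1,1]$ and
define the $2$-polyhedron
\[
S:=(Z\times\{0\})\cup(\Gamma\times J)\subseteq Z\times J .
\]
We call the coordinate in $J$ the \emph{height}. We identify $Z$ with
$Z\times\{0\}\subseteq S$, and we identify $S$ with
$S\times\{0\}\subseteq S\times[0,1]$.

\begin{definition}[Polyhedron $P(c)$]
For a simple closed curve $c\subseteq S$, let
\[
P(c):=(v*X)\cup(S\times[0,1])\cup D .
\]
Here $v$ is a new vertex, the cone $v*X$ is glued to $S\times[0,1]$ along its base
$X$, and $D$ is a disk glued to $S\times[0,1]$ by a PL homeomorphism from
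$\partial D$ to $c\times\{1\}$.
\end{definition}

The polyhedron $P(c)$ is $3$-dimensional. Suppose that $\Delta\subseteq S$ is a
disk such that $\alpha:=c\cap\Delta$ is an arc in $\partial\Delta$. Let $\beta$ be
the complementary closed arc of $\partial\Delta$. Replacing $\alpha$ with $\beta$
turns $c$ into another simple closed curve $c'$. We say that $c'$ arises from $c$
by a \emph{move across $\Delta$}. (These are the usual cellular moves of PL
topology.) Since $c'\cap\Delta=\beta$, the inverse of a move is again a move.

\begin{lemma}
\label{l:move}
If $c'$ arises from $c$ by a move, then $P(c)\searrow Q$ for a subpolyhedron $Q$
which is PL homeomorphic to $P(c')$. In particular, if $P(c')$ is PL collapsible,
then so is $P(c)$.
\end{lemma}

\begin{proof}
Let $\Delta$, $\alpha$ and $\beta$ be as above, and put
$R:=(v*X)\cup(S\times[0,\frac12])$. The polyhedron $R\cup D$ meets
$S\times[\frac12,1]$ in $(S\times\{\frac12\})\cup(c\times\{1\})$. Therefore (C2)
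and (C1) give
\[
P(c)\searrow P_1:=R\cup\bigl((c\cup\Delta)\times[\tfrac12,1]\bigr)\cup D .
\]
The disks $D$ and $\Delta\times\{1\}$ meet exactly in the arc $\alpha\times\{1\}$,
which lies in the boundary of both. Their union is thus a disk with boundary
$c'\times\{1\}$. Consequently,
\[
D':=D\cup(\Delta\times\{1\})\cup(c'\times[\tfrac12,1])
\]
is a disk, and $D'\cap R=\partial D'=c'\times\{\frac12\}$. Hence $Q:=R\cup D'$ is
PL homeomorphic to $P(c')$.

Now consider the $3$-ball $B:=\Delta\times[\frac12,1]$. As
$c\cup\Delta=c'\cup\Delta$, we have $P_1=Q\cup B$. The intersection
\[
B\cap Q=(\Delta\times\{\tfrac12,1\})\cup(\beta\times[\tfrac12,1])
\]
is a disk in $\partial B$. Thus $Q$ arises from $P_1$ by collapsing $B$.
\end{proof}

Next we represent closed walks by simple closed curves in $S$.

\begin{definition}[Staircase]
Let $u=(x_0,\dots,x_m)$ be a closed walk in $X\cup\mu$. Choose heights
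$-1=s_0<s_1<\dots<s_m<s_{m+1}=1$. The segments
\[
\{x_i\}\times[s_i,s_{i+1}]\quad(0\leq i\leq m)
\qquad\text{and}\qquad
x_{i-1}x_i\times\{s_i\}\quad(1\leq i\leq m)
\]
form an arc in $S$ from $(o,-1)$ to $(o,1)$. Together with the arc
$(op\times\{-1,1\})\cup(\{p\}\times J)$, they form a simple closed curve, which we
call a \emph{staircase} of $u$.
\end{definition}

Apart from its point over $p$, the staircase consists of the single edge
$x_{i-1}x_i$ at height $s_i$ (for $1\leq i\leq m$), and of the single point $x_i$
at every height strictly between $s_i$ and $s_{i+1}$. This determines all the
intersections in the following proof.

\begin{lemma}
\label{l:staircase}
Let $u$ and $u'$ be closed walks that are homotopic in $X\cup\mu$. Then any
staircase of $u$ can be transformed into any staircase of $u'$ by a sequence of
moves.
\end{lemma}

\begin{proof}
First we show that the heights do not matter. Let $1\leq i\leq m$ and
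$s_i<s<s_{i+1}$. The rectangle $x_{i-1}x_i\times[s_i,s]$ meets the staircase in
its bottom side and its side over $x_i$. The move across this rectangle raises
$s_i$ to $s$. Given two choices of heights $(s_i)$ and $(s'_i)$ for the same walk,
we can thus raise both to $(\max(s_i,s'_i))$, treating the indices in the order
$m,m-1,\dots,1$. Hence any two staircases of the same walk are related by moves.

It remains to realize (W1) and (W2), each for some choice of heights. For (W1),
suppose that $x_{i-1}=x_{i+1}$. The rectangle $x_{i-1}x_i\times[s_i,s_{i+1}]$
meets the staircase in its bottom side, its top side and its side over $x_i$. The
move across it replaces these three sides with $\{x_{i-1}\}\times[s_i,s_{i+1}]$.
This is a staircase of the shortened walk.

For (W2), suppose that $x_{i-1}=x$, $x_i=z$ and that $xyz$ is a triangle. Choose
the heights so that $s_i=0$. The triangle $xyz\times\{0\}$ lies in $S$, and it
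meets the staircase exactly in $xz\times\{0\}$. The move across it replaces this
edge with $(xy\cup yz)\times\{0\}$. Now fix $0<\varepsilon<s_{i+1}$. The rectangle
$yz\times[0,\varepsilon]$ meets the new curve in its bottom side and its side over
$z$. After the move across this rectangle, the curve traverses $xy$ at height $0$
and $yz$ at height $\varepsilon$. It is a staircase of the extended walk.
\end{proof}

\begin{observation}
\label{o:meridian}
Let $c$ be the staircase of $\mu=(o,a,b,o)$ with
$(s_1,s_2,s_3)=(-\frac12,0,\frac12)$. Then $P(c)$ is PL collapsible.
\end{observation}

\begin{proof}
By (C2) and (C1), we have $P(c)\searrow(v*X)\cup S\cup D_0$, where
$D_0:=D\cup(c\times[0,1])$ is a disk meeting $(v*X)\cup S$ exactly in
$\partial D_0=c$. Let $\Gamma'$ be $\Gamma$ without the open edge $ab$, and put
$R:=(v*X)\cup(\Gamma'\times J)$. Then
\[
(v*X)\cup S\cup D_0=R\cup D_0\cup(ab\times[-1,0])\cup(ab\times[0,1]).
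\]
The only part of $c$ outside $R$ is the open segment $ab\times\{0\}$. Thus each of
the two rectangles meets the union of the other pieces in three of its sides, and
these sides lie in $R\cup D_0$. We collapse both rectangles and get $R\cup D_0$.
The intersection $D_0\cap R$ is an arc in $\partial D_0$, so we may collapse $D_0$
as well. Finally, $R\searrow(v*X)\cup\Gamma'$ by (C2) and (C1). This is a cone
with three pendant edges $oa$, $ob$ and $op$, which is PL collapsible.
\end{proof}

\subsection{The final reduction}

\begin{proposition}
\label{p:reduction}
Let $d\geq 3$. There is an algorithm which, given a closed walk $\lambda$ in $X$,
produces a triangulated $d$-polyhedron $P_\lambda$ and a simple closed curve $\mu$
in its $1$-skeleton with the following properties.
\begin{enumerate}[(i)]
\item $P_\lambda$ is contractible.
\item If $\lambda$ is nullhomotopic in $X$, then $P_\lambda$ is PL collapsible.
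\item If $\lambda$ is not nullhomotopic in $X$, then no PL collapsible
subpolyhedron of $P_\lambda$ contains $\mu$, and $P_\lambda$ admits neither a
CAT(0) metric nor an injective metric.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $d=3$. Choose a staircase $c$ of $u_\lambda$ with rational heights and
put $P_\lambda:=P(c)$. The curve $\mu\subseteq Z\subseteq P_\lambda$ is the circle
used above. To triangulate $P_\lambda$, cut $S$ into triangles and rectangles at
height $0$ and at the heights of the staircase, subdivide the resulting product
cell structure of $S\times[0,1]$ barycentrically, and take cones over the
subcomplexes $X$ and $c\times\{1\}$. All of this is effective.

(i) The polyhedron $(v*X)\cup(S\times[0,1])$ deformation retracts, via the two
product projections, to $(v*X)\cup Z$. Contracting the contractible subcomplex
$(v*X)\cup op$ is then a homotopy equivalence onto the circle $\mu$. The composite
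map takes $\partial D$ to a loop of degree $-1+1+1=1$, since the two copies of
$\lambda$ in $u_\lambda$ become constant. Hence $P_\lambda$ is homotopy equivalent
to a disk.

(ii) If $\lambda$ is nullhomotopic, then $u_\lambda$ is homotopic to $\mu$ in
$X\cup\mu$. By Lemma~\ref{l:staircase}, a sequence of moves transforms $c$ into
the staircase from Observation~\ref{o:meridian}. This observation and repeated
use of Lemma~\ref{l:move} show that $P_\lambda$ is PL collapsible.

(iii) We define a continuous map $r\colon P_\lambda\setminus\{v\}\to Y_\lambda$.
On $(v*X)\setminus\{v\}$, it is the radial projection to $X$. On $S\times[0,1]$,
it is the composition
\[
S\times[0,1]\to S\to Z\to X\cup\mu
\]
of the two product projections and the contraction of $op$ to $o$. Both maps are
the identity on $X$. The image of $\partial D$ is the loop $u_\lambda$, up to
reparametrization. This loop is nullhomotopic in $Y_\lambda$, so $r$ extends over
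$D$.

The map $r$ is the identity on $\mu$. The set $U:=(v*X)\setminus X$ is a
neighborhood of $v$, and $r(U\setminus\{v\})\subseteq X$. Suppose that $\mu$ is
freely homotopic in $P_\lambda\setminus\{v\}$ to a constant loop or to a loop in
$U\setminus\{v\}$. Composing the homotopy with $r$, and using that $Y_\lambda$ is
path-connected, we find that $\mu$ is freely homotopic in $Y_\lambda$ to a loop in
$X$. This contradicts Lemma~\ref{l:twisted}. Hence neither assumption of
Lemma~\ref{l:loops} holds for $\gamma=\mu$, which is exactly (iii).

For $d>3$, we additionally glue a $d$-simplex by one of its vertices to the point
$p\in Z$. The simplex collapses to $p$, so (i) and (ii) remain valid. The proof of
(iii) works as well if we let $r$ map the whole simplex to $o$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:metric}]
The polyhedron $P_\lambda$ is always contractible. If $\lambda$ is nullhomotopic,
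then $P_\lambda$ is PL collapsible, and by Theorem~\ref{t:known} it has all three
properties from Theorem~\ref{t:metric}. If $\lambda$ is not nullhomotopic, then
Proposition~\ref{p:reduction}(iii) shows that $P_\lambda$ is not PL collapsible
and that it has none of the three properties. An algorithm for any of these four
problems would therefore contradict Theorem~\ref{t:word}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:bound}]
Given abstract complexes $K$ and $L$, it is decidable whether $L$ is isomorphic to
a subdivision of $K$. Indeed, realize $K$ inside a standard simplex. We ask for
positions of the vertices of $L$ such that the induced simplexwise linear map is a
bijection onto $|K|$ and sends each simplex of $L$ into a simplex of $K$. This is
a first-order sentence over the reals, so Tarski's algorithm~\cite{Tar51}
applies.

If $f$ existed, then, given a $3$-complex $K$ with $n$ simplices, we could list
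all collapsible complexes with at most $f(n)$ simplices and test each of them in
this way. This would decide whether $K$ is PL collapsible, contrary to
Theorem~\ref{t:main}.
\end{proof}

\section{Undecidability of PL geometric category}
\label{s:category}

Proposition~\ref{p:reduction}(iii) excludes every PL collapsible subpolyhedron
that contains $\mu$. In order to prove Theorem~\ref{t:category}, it is therefore
enough to force some member of a cover to contain $\mu$. For covers by two sets,
an ordinary torus does this by~\cite[Lemma~10]{ST22}. We extend that part of the
lemma to $k$ sets.

Let $\mu$ be a simple closed curve in a polyhedron $P$. Let $T^{k-1}$ be the
product of $k-1$ circles, with a base point $e$, and put $T:=\mu\times T^{k-1}$.
We define $P^+$ by gluing $T$ to $P$ so that $\mu\times\{e\}$ is identified with
$\mu$. (For $k=1$ we have $P^+=P$.)

\begin{lemma}
\label{l:torus}
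\leavevmode
\begin{enumerate}[(i)]
\item If $P$ is PL collapsible, then $\plgcat(P^+)\leq k$.
\item If $P^+$ is the union of contractible subpolyhedra $Q_1,\dots,Q_k$, then
$\mu\subseteq Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Borghini's bound, $T^{k-1}$ is the union of PL collapsible subpolyhedra
$C_1,\dots,C_k$, with repetitions allowed. We may assume that $e\in C_i$ for all
$i$; otherwise we add an arc from $e$ that meets $C_i$ only in its other endpoint.
Then $C_i\searrow\{e\}$. By (C3) and (C1), $P\cup(\mu\times C_i)\searrow P$. These
$k$ subpolyhedra are thus PL collapsible, and they cover $P^+$.

(ii) Let $q_1,\dots,q_k\colon T\to S^1$ be the projections to the circle factors,
with $q_1$ the projection to $\mu$. Let $\xi_j\in H^1(T;\Z_2)$ be the pullback of
the generator of $H^1(S^1;\Z_2)$ under $q_j$. The cup product $\xi_1\cdots\xi_k$
is nonzero.

Suppose that $\mu\not\subseteq Q_1$. Then the restriction of $q_j$ to
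$Q_j\cap\mu$ is nullhomotopic for every $j$, because it is not surjective for
$j=1$ and it is constant for $j\geq 2$. By the homotopy extension property, it
extends over $Q_j\cap P$. Since $(Q_j\cap P)\cap(Q_j\cap T)=Q_j\cap\mu$, the
restriction of $q_j$ to $Q_j\cap T$ extends over all of $Q_j$. As $Q_j$ is
contractible, $\xi_j$ vanishes on $Q_j\cap T$. Thus $\xi_j$ comes from
$H^1(T,Q_j\cap T;\Z_2)$. The subpolyhedra $Q_j\cap T$ cover $T$, so
$\xi_1\cdots\xi_k$ comes from $H^k(T,T;\Z_2)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:category}]
Given $\lambda$, take $P_\lambda$ and $\mu$ from Proposition~\ref{p:reduction} and
compute a triangulation of $P_\lambda^+$. This polyhedron is connected, and it has
dimension $d$ because $k\leq d$. Since $P_\lambda$ is contractible, $P_\lambda^+$
is homotopy equivalent to $T/\mu$, whose homotopy type depends only on $k$.

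If $\lambda$ is nullhomotopic, then $\plgcat(P_\lambda^+)\leq k$ by
Proposition~\ref{p:reduction}(ii) and Lemma~\ref{l:torus}(i).

Conversely, suppose that $\plgcat(P_\lambda^+)\leq k$ while $\lambda$ is not
nullhomotopic. By Lemma~\ref{l:torus}(ii), some PL collapsible subpolyhedron of
$P_\lambda^+$ contains $\mu$. Let $v$ and $U$ be as in the proof of
Proposition~\ref{p:reduction}(iii). The set $U$ is disjoint from $T$, so it is
also a neighborhood of $v$ in $P_\lambda^+$. By Lemma~\ref{l:loops}, $\mu$ is
freely homotopic in $P_\lambda^+\setminus\{v\}$ to a constant loop or to a loop in
$U\setminus\{v\}$. The projection $T\to\mu$ defines a retraction of
$P_\lambda^+\setminus\{v\}$ onto $P_\lambda\setminus\{v\}$. Hence there is such a
homotopy already in $P_\lambda\setminus\{v\}$, and we have excluded this in the
proof of Proposition~\ref{p:reduction}(iii).

Thus $\plgcat(P_\lambda^+)\leq k$ if and only if $\lambda$ is nullhomotopic, and
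Theorem~\ref{t:word} finishes the proof.
\end{proof}

\end{document}
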